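# The $\bar\partial$-equation along leaves and existence of immersed Hölder Levi-flat hypersurfaces in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

This paper is about compact Levi-flat hypersurfaces of low regularity in complex surfaces. In $\mathbb{CP}^n$ with $n\ge3$, real-analytic Levi-flat hypersurfaces were excluded by Lins Neto [LN], smooth ones by Siu [Si], and Lipschitz ones by Cao and Shaw [CS]. The last two proofs use the positivity of the normal bundle of the leaves, which comes from the Fubini–Study metric. Brinkschulte [Bri] later showed that, for smooth hypersurfaces in dimension at least three, this positivity is impossible in any ambient manifold.

The central problem is the case $n=2$, to which the two conjectures ending [CS] are addressed. It is surveyed in [Sh]. Adachi and Brinkschulte [AB] found curvature restrictions. Deroin [De1] considered immersed Levi-flat hypersurfaces in $\mathbb{CP}^2$. He excluded $C^1$ immersions of foliations that carry a harmonic current whose Lebesgue density is bounded above and below. On the side of examples, there are Levi-flat sets with singular points, including fractal ones [AR]. There are also leafwise holomorphic maps of laminations into projective spaces [Gh], [De2], but in $\mathbb{CP}^2$ these constructions do not keep neighboring leaves apart.

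We know of no earlier compact nonsingular Levi-flat hypersurface in $\mathbb{CP}^2$, embedded or immersed, of any regularity. Our main result is that immersed ones exist in every Hölder class below Lipschitz. We write $\mathbb D$ for the unit disc.

**Definition.** Let $0<\alpha<1$, and let $M$ be a closed 3-manifold with a foliation of codimension one. A map from $M$ to a complex surface $X$ is an *immersed Levi-flat hypersurface of class $C^\alpha$* if the following holds near every point of $M$. In a foliation chart $\mathbb D\times(-1,1)$, the map is the restriction of a homeomorphism $h$ from $\mathbb D\times\mathbb D$ onto an open subset of $X$, such that

- $h$ and $h^{-1}$ are locally $\alpha$-Hölder;
- each $h(\mathbb D\times\{w\})$ is a smooth holomorphic curve.

The hypersurface is *embedded* if the map is injective.

**Theorem 1.** *For every $\alpha<1$, the plane $\mathbb{CP}^2$ contains an immersed Levi-flat hypersurface of class $C^\alpha$, all of whose leaves are dense in $M$. So does every smooth projective surface.*

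*More precisely, there is $\varepsilon(\alpha)>0$ with the following property. If $C$ is a smooth connected curve of genus $g\ge2$ in a projective surface and*
$$\Big|\frac{C^2}{2g-2}-1\Big|<\varepsilon(\alpha),$$
*then every neighborhood of $C$ contains such a hypersurface.*

For a plane curve of degree $d$ the quotient is $d/(d-3)$, so every smooth plane curve of large degree qualifies.

The proof embeds $M$ in a Riemann domain over $\mathbb{CP}^2$. Hence a Kähler surface that is locally isometric to $\mathbb{CP}^2$ can contain a compact embedded Levi-flat hypersurface of class $C^\alpha$. In this regularity, curvature near the hypersurface is no obstruction in dimension two.

On some surfaces the same method gives embedded hypersurfaces.

**Theorem 2.** *Let $X$ be a smooth projective surface with nontrivial canonical bundle, and suppose that $K_X\cdot H=0$ for some ample divisor $H$. Then for every $\alpha<1$, $X$ contains an embedded Levi-flat hypersurface of class $C^\alpha$ with dense leaves. This applies to Enriques surfaces, to bielliptic surfaces, and to the blow-up of $\mathbb{CP}^2$ at $r\ge11$ very general points.*

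These results stop short of the original problem in two respects. Our hypersurfaces in $\mathbb{CP}^2$ have self-intersections, and we do not reach Lipschitz regularity. The conjectures of [CS] are not decided here.

The starting point is the Levi-flat circle bundle of a Fuchsian group (see [DO], [Bru]). It is a tube in an affine bundle over a curve $C$, modeled on $K_C$. The normal bundle of a plane curve has larger degree than $K_C$, so by the Milnor–Wood inequality its circle bundle has no foliation transverse to the fibers. We avoid this obstruction by unwrapping the circles and using a fractional power of the fiber coordinate. This gives an approximate solution, which we correct by a stability theorem whose constants do not depend on the covering.

The stability theorem produces the leaves as a holomorphic motion, by solving a Beltrami equation, in the manner of Ahlfors–Bers [AhB] and Mañé–Sad–Sullivan [MSS]. Our weighted Cauchy kernels are of the type used in [BA]. Expansions in the fiber coordinate of the Fuchsian model were used by Adachi [Ad] to construct holomorphic functions.

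Section 1 describes the model and states the stability theorem. In Section 2 we solve $\bar\partial$ along the fibers and along the leaves, and in Section 3 we prove stability. Theorem 1 is proved in Section 4. Section 5 contains the proof of Theorem 2 and two remaining problems.

## 1. The homogeneous Levi-flat hypersurface and its perturbations

On $\mathbb D\times\mathbb C$ we use coordinates $z$ and $\xi=\theta+iy$. We put
$$Y_a=\{|y|<a\},\qquad u=e^{i\xi},$$
and define $w\in\mathbb{CP}^1$ by
$$u=\frac{w-z}{1-\bar zw}.$$
A *leaf* is a component of a level set of $w$. The hypersurface $\widetilde M=\{y=0\}=\{|w|=1\}$ is a union of leaves.

Let $\widetilde G$ be the group of pairs $(\gamma,j)$, where $\gamma\in\operatorname{Aut}\mathbb D$ and $j$ is a branch of $\log\gamma'$. It acts by
$$(z,\xi)\mapsto(\gamma z,\ \xi+\operatorname{Im}j(z)),$$
and this sends $w$ to $\gamma w$. Its center is generated by the element $\tau=(\mathrm{id},2\pi i)$, which translates $\xi$ by $2\pi$.

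Let $Z=(1-|z|^2)\partial_z$ and $\bar Z=(1-|z|^2)\partial_{\bar z}$, with the derivatives taken *at fixed $w$*. Then
$$\bar Z\xi=b(z,\xi):=-i(e^{i\xi}+z),\qquad Z\xi=b'(z,\xi):=i(e^{-i\xi}+\bar z).\tag{1.1}$$
For the coefficient $v$ of a vector field $v\,\partial_\xi$ and for a Beltrami coefficient $\mu$ in the variable $\xi$, set
$$\bar\nabla v=\bar Zv-uv,\qquad \bar\nabla\mu=\bar Z\mu+(\bar u^{-1}-u)\mu,\qquad \nabla\mu=Z\mu+(\bar u-u^{-1})\mu .$$
These are just $\bar Z$ and $Z$, applied to the corresponding coefficients
$$\hat v=w_\xi v,\qquad \nu=\mu\,w_\xi/\overline{w_\xi}$$
in the coordinate $w$. In particular $(\bar\nabla v)_{\bar\xi}=\bar\nabla(v_{\bar\xi})$.

For a function of $z$, or of $(z,\xi)$, we write
$$\|h\|_1=\sup\big(|h|+(1-|z|^2)(|h_z|+|h_{\bar z}|)\big),$$
where the derivatives are now taken at fixed $\xi$.

An *$\varepsilon$-structure* on $Y_5$ is a complex structure whose $(0,1)$-vectors are spanned by
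$$\partial_{\bar\xi}\qquad\text{and}\qquad\bar Z+qZ+V\partial_\xi,\tag{1.2}$$
where $q$ and $V$ are smooth, holomorphic in $\xi$, and satisfy $\|q\|_1,\|V\|_1\le\varepsilon$. A map $(z,\xi)\mapsto(z,\Phi(z,\xi))$ that is $C^1$ along a leaf sends that leaf to a holomorphic curve exactly when
$$E(\Phi):=\bar Z\Phi-b(z,\Phi)+q(z,\Phi)\big(Z\Phi-b'(z,\Phi)\big)-V(z,\Phi)=0\tag{1.3}$$
on the leaf. Indeed, (1.3) says that the complexified tangent plane of the image contains a nonzero $(0,1)$-vector.

**Theorem 1.1.** *For every $\alpha<1$ there is $\varepsilon>0$ with the following property. Suppose that an $\varepsilon$-structure on $Y_5$ is invariant under a subgroup $\Lambda\subset\widetilde G$. Then there is a $\Lambda$-equivariant homeomorphism*
$$\Xi(z,\xi)=(z,\Phi(z,\xi))$$
*from $Y_1$ onto an open subset of $Y_2$ which sends every leaf to a smooth holomorphic curve. Both $\Xi$ and $\Xi^{-1}$ are locally $\alpha$-Hölder.*

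It is essential that $\varepsilon$ does not depend on $\Lambda$.

## 2. The $\bar\partial$-equation along the fibers and along the leaves

Fix $p>4$ and $0<\delta<1/2$ with $1-\delta\ge\alpha$. The constants in Sections 2 and 3 depend only on $p$ and $\delta$.

Off $\widetilde M$, the point $w$ lies in $\mathbb D$ or in its exterior, and we give both their Poincaré metric. A *cell* $Q$ is a lift to $\mathbb D\times\mathbb C$ of a product of two hyperbolic discs, one in $z$ and one in $w$. The discs have a fixed small radius, and the center satisfies $0<|y|\le6$. On $Q$ the function $|y|$ is comparable to a constant $y_Q$, and the four fields
$$Z,\quad\bar Z,\quad y\partial_\xi,\quad y\partial_{\bar\xi}$$
are comparable to unit coordinate fields.

Let $\mathcal H_\beta=\mathcal H_\beta(Y_a)$ be the Banach space of functions $h$ such that $h$ and its derivatives along these four fields have $L^p$ means $O(y_Q^\beta)$ on $Q\cap Y_a$. By Sobolev's inequality,
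$$|h|\lesssim|y|^\beta,\qquad\mathcal H_\beta\cdot\mathcal H_{\beta'}\subset\mathcal H_{\beta+\beta'}.$$
Away from $y=0$ this is an ordinary uniformly local $W^{1,p}$ space. We also use the following spaces, with their natural norms:
$$\begin{aligned}
\mathcal H^1_\beta&=\{h:\ h,\ Zh,\ \bar Zh\in\mathcal H_\beta\},\\
\mathcal F&=\{\varphi\in\mathcal H_0:\ \varphi\text{ is continuous across }\widetilde M,\ \ \varphi_\xi,\varphi_{\bar\xi}\in\mathcal H_{-\delta}\},\\
\mathcal F^1&=\{\varphi:\ \varphi,\ Z\varphi,\ \bar Z\varphi\in\mathcal F\},\\
\mathcal G&=\{g\in\mathcal F:\ g_{\bar\xi}\in\mathcal H_{1/2},\ \ g=0\text{ for }|y|\ge2\}.
\end{aligned}$$
The space $\mathcal F$ is an algebra. If $\varphi\in\mathcal F^1$, then $\varphi_\xi\in\mathcal H^1_{-\delta}$.

We regard $g$, $V$ and $E$ as coefficients of $(0,1)$-forms in $z$. Thus $\widetilde G$ transforms them with a unimodular factor depending only on $z$. All our norms are preserved by $\widetilde G$ up to a uniform factor.

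For $h$ supported in $Y_5$, define the fiberwise transform
$$\mathcal Ch(z,\xi)=\frac1\pi\int\frac{e^{-(\xi-\xi')^2}}{\xi-\xi'}\,h(z,\xi')\,dA(\xi').$$
It commutes with $\widetilde G$, and $(\mathcal Ch)_{\bar\xi}=h$.

**Lemma 2.1.** *The operator $\mathcal C$ is bounded from $\mathcal H_{-\delta}$ to $\mathcal F(Y_5)$, and from $\mathcal H^1_{-\delta}$ to $\mathcal F^1(Y_5)$.*

*Proof.* By invariance it suffices to estimate on a cell $Q$ where $z$ is near $0$. For such $z$ we use $\omega=-i\log w$ as fiber coordinate. The difference $\xi-\omega$ is small, smooth and periodic, and $Z,\bar Z$ are derivatives at fixed $\omega$. We have
$$\mathcal Ch=\int\frac{k(z,\omega,\omega')}{\omega-\omega'}\,h(z,\omega')\,dA(\omega'),$$
where $k$ is smooth and holomorphic in $\omega$, and all its derivatives are $O(e^{-|\omega-\omega'|})$. A derivative in $z$ or $\bar z$ falls on $k$ or on $h$ and produces operators of the same form. So it is enough to prove the first assertion for all such $k$.

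Split $h$ by a cutoff in $\omega'$ at scale $y_Q$. For the part near $Q$, apply the Calderón–Zygmund inequality for each $z$. In the $W^{1,p}$ norm of the cell, this part contributes $O(y_Q^{1-\delta})$ to $\mathcal Ch$ and $O(y_Q^{-\delta})$ to its first fiber derivatives.

The other part is holomorphic in $\omega$ on $Q$. Cover the strip by Whitney discs, and use the inequalities of Hölder and Minkowski. The $l$-th $\omega$-derivative of this part, with or without one derivative in $z$ or $\bar z$, has $L^p$ mean at most a constant times
$$\int_{|\omega-\omega'|>cy_Q}|y'|^{-\delta}\,|\omega-\omega'|^{-1-l}\,e^{-|\omega-\omega'|}\,dA(\omega').$$
For $l=0,1,2$ this is $O(1)$, $O(y_Q^{-\delta})$ and $O(y_Q^{-\delta-1})$, as required.

Finally, $\mathcal Ch$ is continuous, because $h$ is continuous off $\widetilde M$ and $|h|\lesssim|y|^{-\delta}$. ∎

The next proposition is the main linear estimate. It solves $\bar\partial$ along the leaves with a vector field whose *transverse* $\bar\partial$-derivative is bounded.

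**Proposition 2.2.** *There is a linear operator $R$, commuting with $\widetilde G$, with the following property. For $g\in\mathcal G$, the function $v=Rg$ satisfies $\bar\nabla v=g$. With $\mu=v_{\bar\xi}$, we have on $Y_4$*
$$\|v\|_{\mathcal F^1}+\|\mu\|_{\mathcal H^1_0}+\|\nabla\mu\|_{\mathcal H_{1/2}}\lesssim\|g\|_{\mathcal G}.$$

*Proof. Step 1: the operator.* For $|w|\ne1$, let $w_*=w$ if $|w|<1$, and $w_*=1/\bar w$ otherwise. A leaf with this value of $w$ is the universal cover of $\mathbb D\setminus\{w_*\}$. It carries the holomorphic coordinate
$$s=-i\log\frac{z-w_*}{1-\bar w_*z},\qquad \operatorname{Im}s=|y|.$$
For two points $z,\zeta$ of the leaf, put
$$x=s(z)-s(\zeta),\qquad\psi(x)=\Big(\frac{\sin(x/2)}{x/2}\Big)^4,$$
$$K(z,\zeta,w)=\frac{\psi(x)}{\pi(z-\zeta)}\Big(\frac{z-w}{\zeta-w}\Big)^3\Big(\frac{1-|\zeta|^2}{1-\bar\zeta z}\Big)^2.\tag{2.1}$$
With $\hat g=w_\xi g/(1-|z|^2)$, we define $v=\hat v/w_\xi$ by
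$$\hat v(z,w)=\int_{\rm leaf}K(z,\zeta,w)\,\hat g(\zeta,w)\,dA(\zeta).\tag{2.2}$$

The form $K\,d\zeta$ is the product of three invariant factors. They are $\psi(x)$, the form $(z-w)\,d\zeta/(\pi(z-\zeta)(\zeta-w))$, and the square of a cross-ratio of $z,\zeta,w,1/\bar\zeta$. So $R$ commutes with $\widetilde G$.

The kernel is holomorphic in $z$, apart from one pole with principal part $1/(\pi(z-\zeta))$. The zeros of $\psi$ remove the poles on the other sheets. Hence $\hat v_{\bar z}=\hat g$, which is the equation $\bar\nabla v=g$. Moreover, $K$ depends on $\bar w$ only through $\psi(x)$, and
$$\nu=\hat v_{\bar w}=\int K\,\hat g_{\bar w}+\int K_{\bar w}\,\hat g.\tag{2.3}$$

*Step 2: estimates off $\widetilde M$.* By invariance we may assume that $w$ is near $0$ or near $\infty$. In the second case we use $1/w$ as coordinate and call it $w$ again. Then $z$ ranges over the universal cover of a fixed annulus $e^{-6}<|z|<1$, on which $|y|\approx1-|z|$. The function $(1-|z|^2)w_\xi$ and its reciprocal are smooth with bounded derivatives.

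Say that a function has *weight* $\beta$ if its $L^p$ means on cells are $O((1-|z|)^\beta)$. Normalize $\|g\|_{\mathcal G}=1$. Then $\hat g$ has weight $-2$ and $\hat g_{\bar w}$ has weight $-1/2$. Their first derivatives along $Z,\bar Z,\partial_w,\partial_{\bar w}$ have the same weights.

Let $n$ be an integer nearest to $\operatorname{Re}x/2\pi$, so that $|x-2\pi n|\approx|z-\zeta|$. Put $\rho=|1-\bar\zeta z|$, and note that $\rho\ge|z-\zeta|$. If $n\neq0$, or if $\zeta$ is at hyperbolic distance at least a fixed constant from $z$, then
$$|\partial_z^lK|\lesssim(1+|n|)^{-4}(1-|\zeta|)^2\rho^{-3-l},\qquad l=0,1.\tag{2.4}$$

The derivatives of $s$ in $w$ and $\bar w$ are single-valued smooth functions of $z$. So those of $x$ are $O(|z-\zeta|)$. Also $\psi'$ vanishes at every point of $2\pi\mathbb Z$. Consequently, for all $z$ and $\zeta$,
$$|\partial_z^lK_{\bar w}|\lesssim(1+|n|)^{-4}(1-|\zeta|)^2\rho^{-1-l},\qquad l=0,1.\tag{2.5}$$
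Both (2.4) and (2.5) remain true after one more derivative in $w$ or $\bar w$.

We use the standard estimate [FR]: for $a>-1$,
$$\int_{\mathbb D}\frac{(1-|\zeta|)^a}{\rho^{\,t}}\,dA(\zeta)\lesssim\begin{cases}1,&t<a+2,\\(1-|z|)^{a+2-t},&t>a+2.\end{cases}$$
Near the pole we apply the Calderón–Zygmund inequality in $z$. Elsewhere we sum over cells and sheets, as in Lemma 2.1. This gives the following weights.

- If $h$ has weight $-2$, then $\int Kh$ has weight $-1$, $\int K_{\bar w}h$ has weight $0$, and $\partial_z\int K_{\bar w}h$ has weight $-1/2$.
- If $h$ has weight $-1/2$, then $\int Kh$ has weight $0$ and $\partial_z\int Kh$ has weight $-1/2$.

Apply this to (2.2), to (2.3), and to their first derivatives in $w$ and $\bar w$. The functions $\hat v$, $\nu$, $\nu_z$ have weights $-1$, $0$, $-1/2$ respectively, and so do their first derivatives in $w$ and $\bar w$.

The remaining $z$-derivatives are controlled by the interior $L^p$ estimate for $\partial_{\bar z}$, since $\hat v_{\bar z}=\hat g$ and $\nu_{\bar z}=\hat g_{\bar w}$. Returning to $\xi$, we obtain on $Y_5$
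$$v,\ \mu\in\mathcal H^1_0,\qquad\nabla\mu\in\mathcal H_{1/2}.$$

*Step 3: continuity across $\widetilde M$.* The sheets with $n\ne0$ contribute $o(1)$ to $v$ as $y\to0$, because the zeros of $\psi$ make $K\hat g$ of size $O(n^{-4}\rho^{-1})$ there.

On the sheet $n=0$, the points at hyperbolic distance more than $L$ from $z$ contribute at most a constant times
$$(1-|z|)\int_{d(z,\zeta)>L}\rho^{-3}\,dA(\zeta).$$
This tends to $0$ as $L\to\infty$, uniformly in $z$.

Now fix $L$, return to the original coordinates, and let $(z,\xi)$ tend to a point of $\widetilde M$ from either side. Then $w_*$ tends to the unit circle, so $x\to0$ uniformly for $d(z,\zeta)\le L$. The other factors of (2.1), and $g$, are continuous across $|w|=1$. Thus $v$ has the same limit from both sides.

Let $\chi(y)$ equal $1$ on $Y_4$ and have support in $Y_5$. Since $v$ is bounded and continuous, the Cauchy–Pompeiu formula gives
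$$\chi v=\mathcal C(\chi\mu+v\chi_{\bar\xi}).$$
Lemma 2.1 now yields $v\in\mathcal F^1(Y_4)$. ∎

## 3. Stability of the homogeneous hypersurface

The solution of Proposition 2.2 need not be Lipschitz in $\xi$. So $\xi+v$ need not be injective, however small $g$ is. We replace it by a solution of the Beltrami equation with coefficient $v_{\bar\xi}$, and we choose $g$ by a fixed point argument.

*Proof of Theorem 1.1.* Fix two cutoffs depending only on $y$:

- $\chi$ equals $1$ on $Y_3$ and is supported in $Y_4$;
- $\chi_1$ equals $1$ on $Y_1$ and is supported in $Y_2$.

Let $P:\mathcal H_{-\delta}(Y_1)\to\mathcal H_{-\delta}(Y_2)$ be extension by reflection across $|y|=1$, followed by a cutoff in $y$. It is bounded and commutes with $\widetilde G$.

Let $\|g\|_{\mathcal G}\le r$, with $r$ small, and put $v=Rg$ and $\mu=v_{\bar\xi}$. By Lemma 2.1, the operator $\varphi\mapsto\mathcal C(\chi\mu\varphi_\xi)$ has norm $O(r)$ on $\mathcal F^1(Y_4)$. So the equation
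$$\varphi=v+\mathcal C(\chi\mu\varphi_\xi)$$
has a unique solution. The difference $\varphi-v$ has norm $O(r^2)$ in $\mathcal F^1$, and Lipschitz constant $O(r)$ as a function of $g$. The function $\Phi=\xi+\varphi$ satisfies
$$\Phi_{\bar\xi}=\mu\,\Phi_\xi\quad\text{on }Y_3.\tag{3.1}$$

By (1.1), the error $E=E(\Phi)$ is
$$E=g+\bar\nabla(\varphi-v)+iu(e^{i\varphi}-1-i\varphi)+q(z,\Phi)\big(Z\Phi-b'(z,\Phi)\big)-V(z,\Phi).$$
Expand the functions of $\Phi$ in powers of $\varphi$ in the algebra $\mathcal F$, using Cauchy's estimates for $q$ and $V$. We find
$$\|E-g\|_{\mathcal F}\lesssim r^2+\varepsilon,\tag{3.2}$$
and $E-g$ has Lipschitz constant $O(r+\varepsilon)$ in $g$.

In the coordinate $w$, equation (3.1) reads $(\partial_{\bar w}-\nu\partial_w)\Phi=0$. The same operator annihilates every holomorphic function of $\Phi$. It sends $\bar Z\Phi$ to $(\bar Z\nu)\Phi_w$ and $Z\Phi$ to $(Z\nu)\Phi_w$. Applying it to (1.3) and returning to $\xi$, we get on $Y_3\setminus\widetilde M$
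$$E_{\bar\xi}-\mu E_\xi=e\,\Phi_\xi,\qquad e:=\bar\nabla\mu+q(z,\Phi)\nabla\mu=g_{\bar\xi}+q(z,\Phi)\nabla\mu.$$
Equivalently,
$$E_{\bar\xi}=e+h,\qquad h:=\mu E_\xi+e\,\varphi_\xi.\tag{3.3}$$
The function $h$ has norm $O(r(r+\varepsilon))$ in $\mathcal H_{-\delta}$, and Lipschitz constant $O(r+\varepsilon)$.

Define
$$\mathcal Tg=\chi_1\big(g-E+\mathcal CPh\big),$$
where $P$ is applied to the restriction of $h$ to $Y_1$. By (3.2) and Lemma 2.1, $\|\mathcal Tg\|_{\mathcal F}\lesssim r^2+\varepsilon$. On $Y_1$, (3.3) gives
$$(\mathcal Tg)_{\bar\xi}=g_{\bar\xi}-e=-q(z,\Phi)\nabla\mu,$$
which has norm $O(\varepsilon r)$ in $\mathcal H_{1/2}$. On cells away from $\widetilde M$ the weights play no role. Hence
$$\|\mathcal Tg\|_{\mathcal G}\le C(r^2+\varepsilon),$$
and in the same way $\mathcal T$ has Lipschitz constant at most $C(r+\varepsilon)$.

Take $r=2C\varepsilon$, with $\varepsilon$ small. Then $\mathcal T$ is a contraction of the ball of radius $r$. Every step of its definition commutes with $\Lambda$. So the fixed point, which is the limit of the iterates of $0$, is $\Lambda$-invariant. The corresponding $\varphi$ is then invariant as well.

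At the fixed point we have $E=\mathcal CPh$ on $Y_1$. Taking $\partial_{\bar\xi}$ and comparing with (3.3), we get $e=0$ on $Y_1$. Thus $h=\mu\,(\mathcal CPh)_\xi$ there, and
$$\|h\|_{\mathcal H_{-\delta}(Y_1)}\lesssim r\,\|h\|_{\mathcal H_{-\delta}(Y_1)}.$$
It follows that $h=0$, and therefore $E=0$ on $Y_1$.

The functions $\varphi$, $Z\varphi$ and $\bar Z\varphi$ are continuous across $\widetilde M$. So $\Phi$ is $C^1$ along every leaf, including the leaves in $\widetilde M$, and satisfies (1.3). The image of each leaf is a $C^1$ surface with complex tangent planes, hence a smooth holomorphic curve.

It remains to prove injectivity. For fixed $z$, the function $\Phi$ is continuous and its gradient is $O(|y|^{-\delta})$. So it lies in $W^{1,2}_{\rm loc}$. By (3.1) it is quasiregular, with $|\mu|\lesssim\varepsilon$. We may assume $|\varphi|<1/10$.

Suppose that $\Phi(\xi_1)=\Phi(\xi_2)$ with $\xi_1,\xi_2$ in the fiber of $Y_1$. Then $|\xi_1-\xi_2|<1/5$. The image of the circle $|\xi-\xi_1|=1/2$ winds once around $\Phi(\xi_1)$. By Stoïlow's factorization [AIM], this value is taken only once inside the circle. Hence $\xi_1=\xi_2$, and $\Xi$ is an open embedding.

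The gradient bound makes $\Phi$ Hölder of exponent $1-\delta$ in $\xi$. Its fiberwise inverse is quasiconformal with dilatation $1+O(\varepsilon)$, so it is locally uniformly $\alpha$-Hölder when $\varepsilon$ is small [AIM]. Both maps are Lipschitz along the leaves. This proves the Hölder assertions. ∎

## 4. Existence of immersed Levi-flat hypersurfaces in projective surfaces

Let $C=\mathbb D/\Gamma$ be a smooth curve of genus $g\ge2$ in a projective surface $X$, with normal bundle $N$. Put
$$\lambda=\frac{C^2}{2g-2},$$
and let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\widetilde G$.

Give $N$ a metric whose curvature is $\lambda$ times that of the hyperbolic metric on $K_C$. On $\mathbb D$ it has a holomorphic frame of norm $(1-|z|^2)^\lambda$. In this frame, the sections of $N$ are the functions satisfying
$$f(\gamma z)=\kappa(\gamma,j)\,e^{-\lambda j(z)}f(z),\qquad(\gamma,j)\in\widetilde\Gamma.\tag{4.1}$$
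Here $\kappa$ is a unitary character of $\widetilde\Gamma$, and $\kappa(\tau)=e^{2\pi i\lambda}$.

For smooth functions $a$ and $c$ on $\mathbb D$, with $a$ nowhere zero, define
$$A=(1-|z|^2)\frac{a_{\bar z}}a,\qquad B=(1-|z|^2)^2\frac{c_{\bar z}}a-1,\qquad c^*=(1-|z|^2)\frac ca.$$

**Proposition 4.1.** *For every $\alpha<1$ there is $\eta>0$ with the following property. Let $\Lambda$ have finite index in $\widetilde\Gamma$. Suppose that*
$$a\circ\gamma=\kappa\,a,\qquad(c\circ\gamma)\,\gamma'=\kappa\,c$$
*for all elements of $\Lambda$, and that*
$$\|A\|_1\le\eta,\qquad\|B\|_1\le\eta,\qquad|\lambda-1|\,(1+\|c^*\|_1)\le\eta.\tag{4.2}$$
*Then every neighborhood of $C$ contains an immersed Levi-flat hypersurface of class $C^\alpha$, parametrized by $M=\Lambda\backslash\widetilde M$, with dense leaves. If $\lambda=1$ and $\Lambda=\widetilde\Gamma$, it is embedded.*

*Proof.* We first construct coordinates near $C$. Embed $X$ in a projective space. In the affine chart centered at $x\in X$, orthogonal projection of $X$ onto $T_xX$ is biholomorphic near $x$. Its inverse depends smoothly on $x$. Identifying $N$ with $TC^\perp$, we obtain a diffeomorphism $\operatorname{Exp}$ from a neighborhood of the zero section of $N$ onto a neighborhood of $C$. It is holomorphic on the fibers.

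In suitable local holomorphic coordinates on $X$, it has the form
$$(z,f)\mapsto\big(z+O(f),\ f+O(f^2)\big).$$
By Cramer's rule, the $(0,1)$-vectors of $X$ are therefore spanned by $\partial_{\bar f}$ and a field
$$\partial_{\bar z}+q_N\partial_z+V_N\partial_f,\qquad q_N=O(f),\quad V_N=O(f^2),\tag{4.3}$$
whose coefficients are smooth and holomorphic in $f$.

Next let $W=e^{-i\xi}/(1-|z|^2)$, and define its powers by
$$\log W=-i\xi-\log(1-|z|^2).$$
An element $(\gamma,j)$ changes $\log W$ by $-j$. By (1.1), $\bar ZW=-uW$. The function
$$F=a\,W^\lambda+c\,W^{\lambda-1}$$
transforms under $\Lambda$ as in (4.1). It thus defines a map from $\Lambda\backslash(\mathbb D\times\mathbb C)$ to $N$ which is holomorphic in $\xi$. Direct differentiation gives
$$\frac{F_\xi}{aW^\lambda}=-i\big(\lambda+(\lambda-1)c^*u\big),\qquad \frac{\bar ZF}{aW^\lambda}=A+uB-(\lambda-1)(u+c^*u^2).$$
If $\eta$ is small, (4.2) shows that $F_\xi\ne0$ on $\overline{Y_5}$, and that $V_0=-\bar ZF/F_\xi$ satisfies $\|V_0\|_1\lesssim\eta$.

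For small $t>0$, the map
$$\Psi_t=\operatorname{Exp}(z,tF):\ \Lambda\backslash Y_5\to X$$
is a local diffeomorphism, with image as close to $C$ as we wish. By (4.3), the complex structure that it induces has the form (1.2), with
$$q=q_N(z,tF),\qquad V=\frac{t^{-1}(1-|z|^2)V_N(z,tF)-\bar ZF-q\,ZF}{F_\xi}.$$
The quotient $\Lambda\backslash\overline{Y_5}$ is compact. So $\|q\|_1\to0$ and $\|V-V_0\|_1\to0$ as $t\to0$.

We choose $\eta$ small in terms of the constant $\varepsilon$ of Theorem 1.1, and then $t$ small. That theorem provides $\Xi$. The restriction of $\Psi_t\circ\Xi$ to $M$ is the required immersion.

If $\lambda=1$ and $\Lambda=\widetilde\Gamma$, then $F=aW+c$ is injective on each fiber modulo $2\pi$. In that case $\Psi_t$ is injective, and so is $\Psi_t\circ\Xi$.

Finally we check that the leaves are dense. The leaf space of $\widetilde M$ is the universal cover $\mathbb R$ of the unit circle. Let $S\subset\mathbb R$ be closed, nonempty and $\Lambda$-invariant. The image of $\Lambda$ has finite index in $\Gamma$, so it acts minimally on the circle. Since $\Lambda$ contains a power of $\tau$, finitely many translates of $S$ cover $\mathbb R$. Hence $S$ has interior points. The boundary of $S$ is closed, invariant and without interior, so it is empty. Thus $S=\mathbb R$. ∎

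To apply the proposition with $\lambda\ne1$, we need a bound for $c^*$ that does not depend on the curve. We obtain it from the solution of the Ehrenpreis conjecture by Kahn and Markovic [KM]:

> *For any two closed hyperbolic Riemann surfaces and any $k>1$, there are finite unbranched covers of the two surfaces which are $k$-quasiconformally equivalent.*

**Lemma 4.2.** *For every $\eta>0$ there is $L_\eta$ with the following property. Every closed hyperbolic Riemann surface has a finite unbranched cover carrying a smooth function $a$, with $|a|=1$, and a smooth $(1,0)$-form $c\,dz$, such that*
$$\|A\|_1\le\eta,\qquad\|B\|_1\le\eta,\qquad\|c^*\|_1\le L_\eta.$$

*Proof.* Fix a surface of genus two and a smooth map $\vartheta$ from it to $\mathbb R/2\pi\mathbb Z$ which is surjective on fundamental groups. Let $\Sigma$ be the associated cyclic cover of degree $n\ge2$, and put $a_0=e^{i\vartheta/n}$. The first two derivatives of $a_0$ are $O(1/n)$.

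A deck transformation multiplies $a_0$ by $e^{2\pi i/n}$. So $a_0$ has mean zero for the hyperbolic area. Since integration identifies $H^1(\Sigma,K_\Sigma)$ with $\mathbb C$, there is a form $c_0\,dz$ with
$$(c_0)_{\bar z}=a_0(1-|z|^2)^{-2}.$$
For this pair, $B=0$ and $\|A\|_1=O(1/n)$. Fix $n$ large in terms of $\eta$. From now on $\Sigma$, $a_0$ and $c_0$ are fixed.

Given any closed hyperbolic surface, take a $k$-quasiconformal map from one of its finite covers to a finite cover of $\Sigma$. Replace its lift to $\mathbb D$ by the Douady–Earle extension $h$ of the boundary values. This extension is conformally natural, so $h$ is equivariant. It also depends continuously on the boundary values, in the $C^\infty$ topology on compact sets [DE].

Normalize by isometries so that a given point and its image are both $0$. As $k\to1$, the boundary map becomes uniformly close to a rotation. So $h$ becomes $C^3$-close to a rotation near $0$, uniformly in the chosen point.

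Put $a=a_0\circ h$ and $c\,dz=\big(h^*(c_0\,dz)\big)^{1,0}$. For $k$ close enough to $1$, these satisfy the required estimates, with $L_\eta$ determined by $c_0$. ∎

*Proof of Theorem 1.* Take $\eta$ from Proposition 4.1, and put
$$\varepsilon(\alpha)=\frac{\eta}{1+L_{\eta/2}}.$$
Suppose that $|\lambda-1|<\varepsilon(\alpha)$. Lemma 4.2, applied with $\eta/2$, gives a pair $(a_1,c_1)$ on a cover $\mathbb D/\Gamma'$ of $C$.

We next deal with the character $\kappa$. Since $\lambda$ is rational, some power $\kappa^n$ is trivial on $\tau$, and so is a character of $\Gamma$. Write $\kappa^n=\exp(i\int\sigma_1)$, where $\sigma_1$ is a real harmonic 1-form on $C$. Approximate $\sigma_1$ by a real harmonic form $\sigma_2$ with periods in $2\pi\mathbb Q$, and put $\sigma=(\sigma_1-\sigma_2)/n$. Then
$$\kappa=\kappa_0\exp\Big(i\int\sigma\Big),$$
where $\kappa_0$ has finite order and $\sigma$ is as small in $C^1$ as we wish.

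Let $\Lambda$ be the intersection of $\ker\kappa_0$ with the preimage of $\Gamma'$. It has finite index in $\widetilde\Gamma$. Let $S$ be a primitive of $\sigma$ on $\mathbb D$, and put
$$a=e^{iS}a_1,\qquad c=e^{iS}c_1.$$
These functions transform under $\Lambda$ as Proposition 4.1 requires. Moreover,
$$A=A_1+i\bar ZS,\qquad B=B_1+i(\bar ZS)\,c_1^*,\qquad c^*=c_1^*.$$
For small $\sigma$ the estimates (4.2) hold, and Proposition 4.1 applies.

Finally, let $H$ be very ample on $X$, and let $C\in|kH|$ be smooth. By adjunction,
$$\lambda=\frac{k^2H^2}{k^2H^2+kK_X\cdot H}\longrightarrow1\qquad(k\to\infty).$$
So suitable curves exist on every projective surface. ∎

## 5. The embedded case

When $\lambda=1$, no bound for $c^*$ is needed. On the other hand, we can no longer pass to covers. We use instead a curve whose hyperbolic metric is much larger than the ambient one. Fix a Hermitian metric on $X$.

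**Lemma 5.1.** *Let $H$ be very ample, and let $C_0\in|H|$ be smooth of genus at least two. Given a neighborhood $U$ of $C_0$ and $\delta>0$, for all large $k$ there is a smooth curve $C\in|kH|$ in $U$ such that every holomorphic map $\iota:\mathbb D\to C$ satisfies $|\iota'(0)|<\delta$.*

*Proof.* The curve $C_0$ contains no nonconstant entire curve. By Brody's lemma [Bro], we may shrink $U$ so that the holomorphic maps $\mathbb D\to U$ form a normal family of maps into $X$.

Let $\mathcal B\subset H^0(X,H)$ be a small open Euclidean ball, centered at an equation of $C_0$. We choose it so that all sections in $\overline{\mathcal B}$ define smooth curves in $U$. Take a dense sequence $P_1,P_2,\dots$ in $\mathcal B$, defining distinct curves $C_1,C_2,\dots$.

For each $k$, choose a general section $Q$ of $kH$. It does not vanish at the points of $C_i\cap C_j$ for $i<j\le k$. For small $t\neq0$, the curve
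$$\{P_1\cdots P_k=tQ\}$$
is smooth and lies in $U$.

Suppose that, for some $k$, all these curves carry discs with $|\iota'(0)|\ge\delta$. Letting $t\to0$, we obtain such a disc $\iota_k$ in one component $C_{j(k)}$. This disc misses every other $C_i$ with $i\le k$. Otherwise, by Hurwitz's theorem, $P_i$ would vanish on an approximating disc at a point where $Q\ne0$, which is impossible.

If this happens for infinitely many $k$, a subsequence of $\iota_k$ converges to a nonconstant disc $\iota$. It lies in the zero curve of some $P_\infty\in\overline{\mathcal B}$. By Hurwitz's theorem again, for all $i$ with at most one exception, $P_i\circ\iota$ has no isolated zero.

Consider the hyperplanes $\{P:P(\iota(z))=0\}$, for $z\in\mathbb D$. They all contain $P_\infty$. They are not all equal, since $H$ is very ample. At most one complex hyperplane through $P_\infty$ misses $\mathcal B$, so one of them meets $\mathcal B$. A general point $P$ of that intersection is such that $P\circ\iota$ has an isolated zero. This is an open condition on $P$, and so it holds for infinitely many $P_i$. We have reached a contradiction. ∎

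*Proof of Theorem 2.* Replacing $H$ by a multiple, choose $C_0\in|H|$ as in Lemma 5.1. Since $K_X\cdot C_0=0$, the bundle $K_X^{-1}$ has a nowhere vanishing smooth section $s$ on a neighborhood of $C_0$. Let $U$ be a smaller neighborhood.

Take $C\subset U$ from Lemma 5.1, with $\delta$ small and with $k$ so large that $H^1(X,kH)=0$. Then $\lambda=1$. By adjunction,
$$N\otimes K_C^{-1}=K_X^{-1}|_C.$$
So $a=s|_C$ has the transformation law of Proposition 4.1, with $\Lambda=\widetilde\Gamma$.

The function $A$ is the coefficient of the pull-back of the fixed form $\bar\partial s/s$ by the covering map $\mathbb D\to C$. This map has derivative at most $\delta$ with respect to the hyperbolic metric. By Cauchy's estimates, its second derivative is $O(\delta)$. Hence $\|A\|_1=O(\delta)$.

We claim that $K_X|_C$ is nontrivial. By Serre duality, $H^1(X,K_X-C)=0$, so a nonzero section of $K_X|_C$ would extend to $X$. Since $K_X\cdot H=0$, the extension would vanish nowhere, contrary to the hypothesis on $K_X$.

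As $K_X|_C$ has degree zero, it follows that
$$H^1(C,N)=H^0(C,K_X|_C)^*=0.$$
We can therefore solve $c_{\bar z}=a(1-|z|^2)^{-2}$ for a smooth section $c$ of $N$. This gives $B=0$. For small $\delta$, Proposition 4.1 produces the embedded hypersurface.

On Enriques and bielliptic surfaces, $K_X$ is torsion and nontrivial, so any ample $H$ will do.

On the blow-up of $\mathbb{CP}^2$ at $r$ very general points, let $\ell$ be the class of a line and let $E_i$ be the exceptional curves. By Xu's inequality [Xu], the class
$$\ell-\frac{\sqrt{r-1}}r\sum E_i$$
is nef. Its degree against $K_X$ is $\sqrt{r-1}-3$, which is positive for $r\ge11$. The nef class $\ell$ has degree $-3$ against $K_X$. The ample cone is open and convex, so it contains a rational class orthogonal to $K_X$. ∎

The construction cannot give an embedding in $\mathbb{CP}^2$. In each fiber of $N$, the approximate solution $F$ has a tangent direction that turns at mean rate $\lambda$. If $\tau^m$ generates $\Lambda\cap\langle\tau\rangle$, the fiber curve closes after $m$ turns and has turning number $\pm\lambda m$. For a plane curve $\lambda>1$, so the fiber curve crosses itself. The loss of Lipschitz regularity has a different source: we control $\Phi_{\bar\xi}/\Phi_\xi$, but not the argument of $\Phi_\xi$. Two questions therefore remain.

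**Problem 1.** Does $\mathbb{CP}^2$ contain an embedded Levi-flat hypersurface of class $C^\alpha$ for some $\alpha>0$?

**Problem 2.** Does $\mathbb{CP}^2$ contain an immersed Levi-flat hypersurface whose local sheets are Lipschitz graphs?

Theorem 1 shows that a negative answer to Problem 1 would have to use the absence of self-intersections, and that a negative answer to Problem 2 would have to use the Lipschitz condition.

## References

[Ad] M. Adachi, Weighted Bergman spaces of domains with Levi-flat boundary, Trans. Amer. Math. Soc. 374 (2021).

[AB] M. Adachi and J. Brinkschulte, Curvature restrictions for Levi-flat real hypersurfaces in complex projective planes, Ann. Inst. Fourier 65 (2015).

[AhB] L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, Ann. of Math. 72 (1960).

[AR] M. Alkateeb and J. Rebelo, Examples of harmonic foliated currents and singular Levi-flats on the projective plane, arXiv:2304.03744.

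[AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[BA] B. Berndtsson and M. Andersson, Henkin–Ramirez formulas with weight factors, Ann. Inst. Fourier 32 (1982).

[Bri] J. Brinkschulte, On the normal bundle of Levi-flat real hypersurfaces, Math. Ann. 375 (2019).

[Bro] R. Brody, Compact manifolds and hyperbolicity, Trans. Amer. Math. Soc. 235 (1978).

[Bru] M. Brunella, On the dynamics of codimension one holomorphic foliations with ample normal bundle, Indiana Univ. Math. J. 57 (2008).

[CS] J. Cao and M.-C. Shaw, The $\bar\partial$-Cauchy problem and nonexistence of Lipschitz Levi-flat hypersurfaces in $\mathbb CP^n$ with $n\ge3$, Math. Z. 256 (2007).

[De1] B. Deroin, Hypersurfaces Levi-plates immergées dans les surfaces complexes de courbure positive, Ann. Sci. École Norm. Sup. 38 (2005).

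[De2] B. Deroin, Laminations dans les espaces projectifs complexes, J. Inst. Math. Jussieu 7 (2008).

[DO] K. Diederich and T. Ohsawa, Harmonic mappings and disc bundles over compact Kähler manifolds, Publ. RIMS 21 (1985).

[DE] A. Douady and C. Earle, Conformally natural extension of homeomorphisms of the circle, Acta Math. 157 (1986).

[FR] F. Forelli and W. Rudin, Projections on spaces of holomorphic functions in balls, Indiana Univ. Math. J. 24 (1974).

[Gh] É. Ghys, Laminations par surfaces de Riemann, Panoramas et Synthèses 8 (1999).

[KM] J. Kahn and V. Markovic, The good pants homology and the Ehrenpreis conjecture, Ann. of Math. 182 (2015).

[LN] A. Lins Neto, A note on projective Levi flats and minimal sets of algebraic foliations, Ann. Inst. Fourier 49 (1999).

[MSS] R. Mañé, P. Sad and D. Sullivan, On the dynamics of rational maps, Ann. Sci. École Norm. Sup. 16 (1983).

[Sh] R. Shafikov, Levi-flats in $\mathbb{CP}^n$: a survey for nonexperts, arXiv:2501.15710.

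[Si] Y.-T. Siu, Nonexistence of smooth Levi-flat hypersurfaces in complex projective spaces of dimension $\ge3$, Ann. of Math. 151 (2000).

[Xu] G. Xu, Curves in $\mathbb P^2$ and symplectic packings, Math. Ann. 299 (1994).
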